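\documentclass[12pt,a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}

\newcommand{\re}{{\mathbb R}}
\newcommand{\co}{{\mathbb C}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cR}{{\mathcal{R}}}
\newcommand{\ord}{{\rm ord}\,}

\newcommand{\bb}{{\boldsymbol b}}
\newcommand{\bc}{{\boldsymbol c}}
\newcommand{\be}{{\boldsymbol e}}
\newcommand{\bn}{{\boldsymbol n}}
\newcommand{\bq}{{\boldsymbol q}}
\newcommand{\bt}{{\boldsymbol t}}
\newcommand{\bv}{{\boldsymbol v}}
\newcommand{\bx}{{\boldsymbol x}}
\newcommand{\by}{{\boldsymbol y}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}

\title{Invariant measure and the polynomial Birkhoff conjecture for magnetic billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the polynomial Birkhoff conjecture for magnetic billiards on the plane, the sphere,
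and the hyperbolic plane: in any nonzero constant field, a mirror that admits a first integral
polynomial in the velocity has constant curvature. The proof continues an invariant measure
to the complex domain. We also find all piecewise smooth tables with such an integral and,
when the trajectories are circles, extend the theorem to rational integrals.

\smallskip

\begin{flushright}
\noindent \textbf{AMS 2020} {\em subject classification: 37C83, 37J30, 37J35, 53A04}
\end{flushright}
\end{abstract}
\bigskip

\begin{center}
\textbf{1. Introduction}
\end{center}
\medskip

An invariant measure is the usual explanation of why a chain of chords or circles closes up.
It can also serve the opposite purpose. If a billiard is integrable, then its invariant measure
must have a very special form, and one may try to show that no such measure exists.
We carry this out for billiards in a magnetic field.

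The {\em Birkhoff conjecture} says that the ellipse is the only integrable convex billiard table.
Its polynomial version, due to Bolotin~\cite{Bo1, Bo2}, concerns first integrals that are
polynomial in the velocity. That version was proved on all surfaces of constant curvature by the
work of Bialy and Mironov~\cite{BM2} and of Glutsyuk~\cite{G1}. A proof of the smooth
near-boundary version has recently been announced in~\cite{OA}.

In a {\em magnetic billiard} the particle moves with unit speed along curves of constant geodesic
curvature $\beta \ne 0$ and reflects from the mirror by the usual law. On the plane these curves
are the Larmor circles of radius $1/|\beta|$. The billiard in a disc is integrable, because
the distance from the Larmor centre to the centre of the disc is conserved. The ellipse, on the
other hand, shows chaotic motion in the experiments of Robnik and Berry~\cite{RB}, see also~\cite{BK}.
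Bialy~\cite{Bi} proved that only the disc has its entire phase cylinder foliated by non-contractible
invariant curves. In 2016 Bialy and Mironov~\cite{BM1} conjectured that the disc is the only
integrable table, and in particular the following.
\smallskip

\noindent \textbf{Polynomial Birkhoff conjecture for magnetic billiards.}
{\em If the magnetic billiard in a bounded convex domain has a non-constant first integral
polynomial in the velocity, then the domain is a disc.}
\smallskip

They showed that, for a non-circular integrable table in a weak field, the curves parallel to the
boundary at distance $1/|\beta|$ are algebraic and have no singular points in~$\co^2$.
This rules out the ellipse. For an arbitrary non-circular table, it rules out all but finitely many
values of~$\beta$. Results of this kind were then obtained on the sphere and the hyperbolic
plane~\cite{BM3} and for strong fields~\cite{BMS}. The method needs a singular point in the finite
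part of a parallel curve, and for particular values of $\beta$ the cusps may escape to infinity.
As far as we know, those values have not been excluded, so the conjecture has remained open.

We prove it for every $\beta \ne 0$ on all three surfaces (Theorem~\ref{th1}). The result is local,
needs no convexity, and assumes only that the mirror is $C^2$. We make no claim about
integrals that are merely smooth or analytic.

Our measure has an analogue in the proof of Emch's closing theorem by Avksentyev and Protasov~\cite{AP}.
They consider circles $\omega$ doubly tangent to a curve $\{F = 0\}$, which is a pair of circles or
a cyclic, and the distance $h$ to the chord of contact. The restriction of $F$ to $\omega$ is
proportional to $h^2$, while a small motion of $\omega$ displaces its points proportionally to~$h$.
Together these facts give an invariant measure. A magnetic billiard has its own family of
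doubly tangent circles: the circles of radius $1/|\beta|$ centred on the mirror. The collision points
and the Larmor centres alternate as in the Zigzag theorem~\cite{BHH}. Two similar steps apply
to this family, with a first integral in the role of~$F$. The outcome is a measure on the mirror with
two expressions, one through $F$ and one through the curvature~$\kappa$.
Their equality is a form of an equation found in~\cite{BM1, BM3}, which goes back to
Tabachnikov's work on outer billiards~\cite{T}. The new step is to show that the first
expression cannot vanish at a complex point where $\kappa = \beta$, even if this point is at infinity.
The second expression does vanish there.

Section~2 contains the statement and its special cases. We construct the measure in Section~3 and
prove the theorem in Section~4. Piecewise smooth tables are treated in Section~5 and rational
integrals in Section~6. Up to that point we use the fact that a polynomial integral is a polynomial
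of the Larmor centre. It is proved in Section~7, independently of Sections~4--6.

Throughout the paper $K \in \{0, 1, -1\}$, and $M$ is the surface of curvature $K$ given in $\re^3$ by
$K(x^2+y^2)+z^2 = 1$, with $z>0$ if $K \le 0$. Its metric is induced by the form
$\langle \bx, \bx\rangle = x^2+y^2+Kz^2$. Orientation-preserving isometries of $M$ are called
{\em motions}; they are linear maps of $\re^3$ with determinant one. A tangent vector $\bv$ turned
through $+\pi/2$ is denoted by~$\bv^{\perp}$, and $(1,0,0)^\perp = (0,1,0)$ at the point $(0,0,1)$.
After a reflection of $M$ we may assume that $\beta > 0$.

\bigskip

\begin{center}
\textbf{2. The main result}
\end{center}
\medskip

Between collisions, the position $\bq$ and the unit velocity $\bv$ satisfy
$\dot \bq = \bv$, $\dot \bv = \beta \bv^{\perp} - K\bq$, $\dot \bv^{\perp} = -\beta \bv$.
Hence the vector
$$
\bc \ = \ \beta\, \bq \, + \, \bv^{\perp}
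$$
is conserved. We call it the {\em centre} of the trajectory. All centres form one orbit $S$ of the
group of motions. It is a connected analytic surface lying on
$K(x^2+y^2)+z^2 = K+\beta^2$, and the map $(\bq, \bv) \mapsto \bc$ is a submersion onto~$S$.

\begin{defi}\label{d1}
Let $D \subset M$ be a connected open set and let $\gamma$ be a $C^2$ arc on its boundary.
A polynomial integral for the mirror $\gamma$ is a non-constant real function $\cF(\bq, \bv)$,
$\bq \in D\cup \gamma$, $|\bv| = 1$, such that

1) $\cF$ is a polynomial in $\bv$ of bounded degree with coefficients continuous in $\bq$;

2) $\cF$ is constant along the trajectories in $D$;

3) for $\bq \in \gamma$, the function $\cF$ does not change when $\bv$ is reflected in the
tangent to~$\gamma$.
\end{defi}

\begin{theorem}\label{th1}
Let $\beta \ne 0$. A $C^2$ mirror has a polynomial integral if and only if its geodesic curvature
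is constant.
\end{theorem}

Let us see what this says on each surface.
\smallskip

\textbf{1. The plane.} Here $S$ is the plane $z=\beta$, and $\bc/\beta$ is the Larmor centre.
An integrable mirror is a circular arc or a segment. So a convex table with a $C^2$ boundary and
a polynomial integral is a disc; corners are excluded in Section~5. The field may be weak, strong,
or equal to the curvature of the mirror at some points.
\smallskip

\textbf{2. The sphere, and the hyperbolic plane with $\beta > 1$.} The trajectories are circles
centred at $\bc/\sqrt{K+\beta^2}$, and $S$ is a sphere or one sheet of a hyperboloid.
Theorem~\ref{th1} removes the exceptional values of the field left in~\cite{BM3}.
\smallskip

\textbf{3. The hyperbolic plane with $\beta \le 1$.} The trajectories are horocycles or equidistant
curves. The surface $S$ is a half-cone without its vertex or a one-sheeted hyperboloid.
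Our proof covers this case without changes.
\smallskip

For $\beta = 0$ the theorem is false, since every conic has a quadratic integral.

\bigskip

\begin{center}
\textbf{3. The invariant measure}
\end{center}
\medskip

Let $\bq(s)$ be the arc length parametrization of $\gamma$, let $\bn = \bt^{\perp}$ be the normal to
the unit tangent $\bt$, and let $\kappa$ be the geodesic curvature. Then
\begin{equation}\label{frenet}
\bq' = \bt, \qquad \bt' = \kappa\, \bn - K\bq, \qquad \bn' = -\kappa\, \bt\, .
\end{equation}
The matrix $g(s)$ with columns $\bt, \bn, \bq$ is a motion. Equations~(\ref{frenet}) mean that
$g'\bx = g\, \xi_{\kappa}(\bx)$ for all $\bx \in \re^3$, where $\xi_\kappa$ is the linear vector field
\begin{equation}\label{xi}
\xi_{\kappa} \ = \ (z-\kappa y)\, \partial_x \, + \, \kappa x\, \partial_y \, - \, Kx\, \partial_z\, .
\end{equation}
It is tangent to $S$. The trajectory that passes through $\bq(s)$ at an angle $\varphi$ to $\bt$ has the centre
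$$
\bc(s, \varphi) \ = \ g(s)\, \omega(\varphi), \qquad \mbox{where} \qquad
\omega(\varphi) \, = \, (-\sin \varphi, \, \cos \varphi, \, \beta)\, .
$$
For a fixed $s$, these centres form a circle $\omega_s \subset S$. The circles $\omega_s$ touch the two
curves $\alpha_0 = \beta\bq + \bn$ and $\alpha_1 = \beta \bq - \bn$ at $\varphi = 0$ and $\varphi = \pi$.
In the frame $g(s)$, the signed distance from a point of $\omega_s$ to the chord of contact is $h = \sin \varphi$.

The reflection changes $\varphi$ to $-\varphi$. By Proposition~\ref{p5} of Section~7, a polynomial
integral has the form $\cF = F(\bc)$, where $F$ is a real polynomial that is non-constant on $S$.
Thus, the hypothesis of Theorem~\ref{th1} becomes
\begin{equation}\label{even}
\Phi(s, \varphi) \ = \ F\bigl(\bc(s, \varphi)\bigr) \quad \mbox{is an even function of } \varphi\, .
\end{equation}

The surface $S$ carries the area form $\Omega = dx\wedge dy/z$, which is invariant under motions.
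For $K=0$ this is clear. For $K \ne 0$ it is the quotient of $dx \wedge dy \wedge dz$ by the
differential of $\frac12\bigl(K(x^2+y^2)+z^2\bigr)$, and this also defines $\Omega$ where $z=0$.
We first check that the moving circle sweeps out area at the rate~$h$.

\begin{prop}\label{p1}
We have $\bc^{*}\Omega = h\, d\varphi \wedge ds$. For $\varphi = 0$ we have
$\partial_s \bc = (\kappa - \beta)\, \partial_{\varphi} \bc = (\beta - \kappa)\, \bt$.
If~(\ref{even}) holds, then $F$ is constant on $\alpha_0$.
\end{prop}
{\tt Proof.} By~(\ref{xi}),
$$
g^{-1}\partial_{\varphi}\bc = (-\cos \varphi, \, -\sin \varphi, \, 0), \qquad
g^{-1}\partial_{s}\bc = (\beta - \kappa \cos \varphi, \, -\kappa \sin \varphi, \, K\sin \varphi).
$$
The determinant of the first two coordinates of these vectors equals $\beta \sin \varphi$, and
$z = \beta$ on~$\omega$. This gives the first claim, and $\varphi = 0$ gives the second.
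Finally, $\Phi_s(s,0) = (\kappa - \beta)\, \Phi_{\varphi}(s,0) = 0$.

{\hfill $\Box$}
\medskip

Let $\delta$ be a regular level curve of $F$ and let $\rho$ be the one-form on $\delta$ defined by
$dF \wedge \rho = \Omega$. Suppose that $\omega_s$ crosses $\delta$ transversally at
$\bx = \bc(s, \varphi)$ and $\by = \bc(s, -\varphi)$. When the circle moves, Proposition~\ref{p1} gives
$\rho(d\bx) = h\, ds/\Phi_{\varphi}$. Both $h$ and $\Phi_{\varphi}$ are odd, and therefore
$\rho(d\bx) = \rho(d\by)$. So $\rho$ is an invariant measure, just as in Emch's theorem.
We need this measure in the limit where $\delta$ tends to the envelope~$\alpha_0$.

Assume that $\gamma$ is analytic. The function $\Phi$ is non-constant, because the image of
$\bc$ contains an open part of~$S$. Hence, for some constant $c$ and some integer $k \ge 1$,
\begin{equation}\label{A}
\Phi(s, \varphi) \ = \ c \, + \, A(s)\, h^{2k} \, + \, O(h^{2k+2})\quad \mbox{as } \varphi \to 0,
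\qquad A \not\equiv 0\, .
\end{equation}

\begin{prop}\label{p2}
Let $\gamma$ be analytic, let $\kappa \ne \beta$ on $\gamma$, and let~(\ref{even}) hold. Then
\begin{equation}\label{main}
A^3\, (\kappa - \beta)^{2k} \ \equiv \ {\rm const} \ \ne \ 0\, .
\end{equation}
\end{prop}
{\tt Proof.} The curve $\alpha_0$ is regular and $F = c$ on it. Near a generic point of $\alpha_0$ we
can write $F - c = \pm\, G^{\, l}$, where $G$ is an analytic function on $S$ with $G=0$ and $dG \ne 0$
on~$\alpha_0$. Near this point choose an analytic function $\tau$ such that $\Omega = dG \wedge d\tau$.
Thus $d\tau$ is the invariant measure on the level curves. Since $\omega_s$ touches $\alpha_0$, we have
$$
G\circ \bc \, = \, a(s)\, \varphi^2 + b(s)\, \varphi^3 + O(\varphi^4), \qquad
\tau \circ \bc \, = \, \tau_0(s) + \tau_1(s)\, \varphi + O(\varphi^2).
$$
By Proposition~\ref{p1}, $\tau_0' = (\kappa - \beta)\, \tau_1$ and
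$$
\sin \varphi \ = \ (G\circ \bc)_{\varphi}\, (\tau \circ \bc)_s - (G\circ \bc)_{s}\, (\tau \circ \bc)_{\varphi}
\ = \ 2a\tau_0'\, \varphi \, + \, \bigl(3b\tau_0' + 2a\tau_1' - a'\tau_1\bigr)\varphi^2 + O(\varphi^3).
$$
The linear term gives $2a\tau_0' = 1$. In particular $a \ne 0$, so $l=k$ and $A = \pm a^k$.
The coefficient of $\varphi^{2k+1}$ in $\Phi$ equals $\pm k a^{k-1}b$, hence $b=0$ by~(\ref{even}).
Now the quadratic term gives $2a\tau_1' = a'\tau_1$, that is, $\tau_1^2 = Ca$ with a constant~$C$. Therefore
$$
1 \ = \ (2a\tau_0')^2 \ = \ 4C\, a^3\, (\kappa - \beta)^2 .
$$
This proves~(\ref{main}) on a small interval, and by analyticity on the whole of~$\gamma$.

{\hfill $\Box$}
\medskip

So the limit measure $d\tau = ds/(2a)$ is proportional both to $|A|^{-1/k}\, ds$ and to
$|\kappa - \beta|^{2/3}\, ds$. The latter is the magnetic analogue of Lazutkin's
parameter~\cite{L, BK}.

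\bigskip

\begin{center}
\textbf{4. Proof of the main theorem}
\end{center}
\medskip

We first pass to the complex domain. That an integrable mirror is algebraic was shown
in~\cite{BM1, BM3}; we need the following local form of this fact.

\begin{lemma}\label{l1}
Suppose that on an interval $I$ the curvature $\kappa$ is non-constant, $\kappa \ne \beta$, and
$\alpha_0$ lies on an algebraic curve. Then there is a subinterval on which $\kappa$ is non-constant
and $g$ is analytic, with the following property. It can be identified with an arc of a compact
connected Riemann surface~$\Gamma$, on which $\kappa$ and the entries of $g$ are meromorphic
functions and $ds$ is a meromorphic differential.
\end{lemma}
{\tt Proof.} Since $\alpha_0' = (\beta - \kappa)\bt \ne 0$, the curve $\alpha_0$ meets a given finite set
only at isolated values of~$s$. A continuous function that is locally constant outside a closed
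discrete set is constant. Hence we can shrink $I$ so that $\alpha_0$ avoids the given finite set and $\kappa$
remains non-constant. In this way we achieve that $\alpha_0(I)$ is a smooth arc of an irreducible
algebraic curve, and that one of the coordinates, call it $u$, is a regular parameter on it.
Then $\alpha_0$ and its unit tangent $\pm\bt$ are analytic algebraic functions of~$u$.

If $K=0$, then $\bn = \bt^{\perp}$ and $\bq = (\alpha_0 - \bn)/\beta$. If $K = \pm 1$, then $\bq$ solves the system
$$
\langle \bq, \bt\rangle = 0, \qquad \langle \bq, \alpha_0\rangle = K\beta, \qquad \langle \bq, \bq\rangle = K .
$$
This solution is simple, because the gradients $\bt,\ \beta\bq + \bn,\ 2\bq$ are linearly independent.
In both cases $\bq$ and $\bn = \alpha_0 - \beta\bq$ are analytic algebraic functions of~$u$.
By~(\ref{frenet}), so are $ds/du \ne 0$ and~$\kappa$. We take for $\Gamma$ the Riemann surface of the field
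generated by these algebraic functions.

{\hfill $\Box$}
\medskip

Next we write the polynomial $F$ in the moving frame. Let $V$ be the finite-dimensional space of
functions on $S$ given by complex polynomials of degree at most $\deg F$. The fields $\xi_{\kappa}$ act on~$V$.
Put $f(s) = F\circ g(s) \in V$. Then $f' = \xi_{\kappa} f$ and $\Phi(s, \varphi) = f(s)\bigl(\omega(\varphi)\bigr)$.

The symmetry $x \mapsto -x$ preserves $S$, takes $\omega(\varphi)$ to $\omega(-\varphi)$, and changes the
sign of~$\xi_{\kappa}$. Let $f = f_+ + f_-$, where $f_+$ is even and $f_-$ is odd in~$x$.
Then $f_+' = \xi_{\kappa} f_-$ and $f_-' = \xi_{\kappa} f_+$. Wherever $\kappa$ is differentiable, we obtain
\begin{equation}\label{sys}
f_+' \, = \, \xi_{\kappa} f_-\, , \qquad \quad f_-'' - \xi_{\kappa}^2 f_- \, = \, \kappa'\, H f_+\, ,
\end{equation}
where $H = x\partial_y - y\partial_x$. Denote by $V_0 \subset V$ the subspace of odd functions that vanish
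on the circle~$\omega$. Condition~(\ref{even}) says exactly that $f_-(s) \in V_0$ for all~$s$.

\begin{lemma}\label{l2}
Let $\kappa_0 \in \re$ and $\lambda \in \co$. If $v \in V_0$ and $\xi_{\kappa_0}^2 v = \lambda v$, then $v=0$.
\end{lemma}
{\tt Proof.} Write $\xi = \xi_{\kappa_0}$. Since $\beta \ne 0$, for at least one of the values
$\varphi_0 \in \{0, \pi\}$ we have $\beta - \kappa_0\cos \varphi_0 \ne 0$. At the point $\omega(\varphi_0)$
we then have $x=0$ and $\xi x \ne 0$. Choose analytic coordinates $(\sigma, \eta)$ on $S$ near this point
such that $\xi = \partial_{\sigma}$ and the curve $x=0$ is given by $\sigma = 0$.
The odd function $v$ vanishes on that curve. Hence $v = w(\eta)\, Y(\sigma)$, where
$Y'' = \lambda Y$, $Y(0)=0$, $Y'(0)=1$.

Take $\varphi \ne \varphi_0$ close to $\varphi_0$. At the point $\omega(\varphi)$ the coordinate $\sigma$ is
small and nonzero, so $Y(\sigma) \ne 0$. Since $v$ vanishes there, so does $w(\eta)$.
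By the computation in Proposition~\ref{p1}, $\Omega(\omega', \xi) = \sin \varphi \ne 0$.
Thus $\omega$ is transversal to $\xi$ at these points, and $\eta$ is not constant along it.
Consequently $w$ vanishes on an interval, and $v$ vanishes on an open subset of~$S$.
As $S$ is connected and $v$ is analytic, $v=0$.

{\hfill $\Box$}
\medskip

The lemma fails without the field. For $K=1$ and $\beta = \kappa_0 = 0$, the function $v = xz$
is a counterexample.

In the setting of Lemma~\ref{l1}, the maps $f_{\pm}$ are meromorphic on $\Gamma$, since they depend polynomially
on~$g$. Equations~(\ref{sys}) and the inclusion $f_- \in V_0$ extend to all of~$\Gamma$.
The next statement is the key one. It allows the frame $g$ to have a pole at the point in question.

\begin{prop}\label{p3}
Let~(\ref{even}) hold and let $\Gamma$ be as in Lemma~\ref{l1}. If $\kappa(p) = \beta$ at a point
$p \in \Gamma$, then $f_+$ is holomorphic at~$p$.
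\end{prop}
{\tt Proof.} Let $t$ be a local parameter with $t(p)=0$. The order of a meromorphic vector function is
the least exponent in its Laurent series. The operator $\xi_{\kappa}$ is holomorphic in~$t$,
so it does not decrease the order.

Suppose first that $ds$ is holomorphic at $p$. From $df/dt = (ds/dt)\, \xi_{\kappa} f$ we get
$\ord (df/dt) \ge \ord f$. This is impossible at a pole. Hence $f$ and $f_+$ are holomorphic.

Now let $ds$ have a pole at $p$. Then
$$
\frac{d}{ds} \ = \ \mu(t)\, t\, \frac{d}{dt}\, ,
$$
where $\mu \not\equiv 0$ is holomorphic; it may vanish at $t=0$. If $f_- \equiv 0$, then $f_+$ is constant
by~(\ref{sys}). Otherwise $f_- = t^n\bigl(v + O(t)\bigr)$ with $n \in {\mathbb Z}$ and a nonzero $v \in V_0$, and
$$
f_-'' - \xi_{\kappa}^2 f_- \ = \ t^n\, \Bigl( n^2\mu(0)^2\, v \, - \, \xi_{\beta}^2\, v \, + \, O(t)\Bigr).
$$
By Lemma~\ref{l2}, the order of this expression is exactly~$n$. The order of
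$\kappa' = \mu\, t\, d\kappa/dt$ is at least $\ord \mu + 1$. So the second equation in~(\ref{sys}) gives
$n \ge \ord \mu + 1 + \ord f_+$. The first one now yields
$$
\ord f_+' \ \ge \ n \ \ge \ \ord \mu \, + \, 1 \, + \, \ord f_+\, .
$$
If $f_+$ had a pole, we would have $\ord f_+' = \ord \mu + \ord f_+$, a contradiction.

{\hfill $\Box$}
\medskip

{\tt Proof of Theorem~\ref{th1}.} Suppose that~(\ref{even}) holds and $\kappa$ is not constant.
By continuity, there is an interval on which $\kappa$ is non-constant and $\kappa \ne \beta$.
By Proposition~\ref{p1}, $\alpha_0$ lies on a level curve of $F$, so Lemma~\ref{l1} applies.
The coefficient $A$ in~(\ref{A}) is the coefficient of $\varphi^{2k}$ in $f_+\bigl(\omega(\varphi)\bigr)$.
It is therefore a fixed linear functional of~$f_+$. Hence $A$ is meromorphic on~$\Gamma$, and
identity~(\ref{main}) holds on all of~$\Gamma$.

A non-constant meromorphic function on a compact Riemann surface takes every value. So
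$\kappa(p) = \beta$ for some $p \in \Gamma$. By Proposition~\ref{p3}, $A$ is finite at~$p$.
Then the left-hand side of~(\ref{main}) vanishes at $p$, which is impossible.

Conversely, let $\kappa$ be constant. If $K \ne 0$, then $\be = \kappa\bq + \bn$ is a constant nonzero vector
by~(\ref{frenet}). The function $F = \langle \bc, \be\rangle$ is an integral, since
$\Phi = K\beta\kappa + \cos \varphi$. If $K=0$, the mirror lies on a circle or on a line.
We take the squared distance from the Larmor centre to the centre of that circle, or its signed
distance to that line.

{\hfill $\Box$}

\bigskip

\begin{center}
\textbf{5. Generalization to piecewise smooth tables}
\end{center}
\medskip

Without a field there are many integrable tables with corners, bounded by arcs of confocal conics
and by segments~\cite{Bo2, G1}. The field destroys all of them. An integral of a table $D$ is a
function that satisfies Definition~\ref{d1} for every smooth arc of~$\partial D$.

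\begin{theorem}\label{th2}
Let $\beta \ne 0$ and let $D \subset M$ be a connected open set bounded by piecewise $C^2$ curves.
The magnetic billiard in $D$ has a polynomial integral if and only if all arcs of $\partial D$ lie on
orbits of the same one-parameter group of motions.

In particular, if such a table is bounded and its boundary consists of finitely many disjoint simple closed curves,
then it is a disc or an annulus between concentric circles.
\end{theorem}

An arc of constant curvature lies on an orbit of the one-parameter group generated by the motions $g(s)g(s_0)^{-1}$.
We say that this group {\em slides} the arc.

\begin{prop}\label{p4}
If $\kappa$ is constant and~(\ref{even}) holds, then $F$ is invariant on $S$ under the group that slides~$\gamma$.
\end{prop}
{\tt Proof.} Let $L \subset V_0$ be the linear span of all $f_-(s)$. By~(\ref{sys}),
$\xi_{\kappa}^2 f_-(s) = f_-''(s) \in L$, so $L$ is invariant under~$\xi_{\kappa}^2$.
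By Lemma~\ref{l2} it contains no eigenvector, hence $L = 0$. Then $f_+' = 0$, and $F\circ g(s)$ does not depend on~$s$.

{\hfill $\Box$}
\medskip

{\tt Proof of Theorem~\ref{th2}.} By Proposition~\ref{p5}, an integral is given by one polynomial $F$
on the whole table. By Theorem~\ref{th1} and Proposition~\ref{p4}, every arc has constant curvature and
$F$ is invariant under its sliding group. Suppose that two of these groups are different.
Their generators span a two-dimensional subspace $\Pi$ of the Lie algebra of motions.
As vector fields on $S$, the generators are parallel wherever $dF \ne 0$, and hence everywhere.
So $\Pi$ contains the one-dimensional stabilizer of each point of~$S$.

The stabilizer of $\omega(0)$ is spanned by $\xi_{\beta} = \xi_0 + \beta H$. The stabilizers of the
other points $\omega(\varphi)$ are obtained from it by rotations about the $z$-axis. These rotations
fix $H$ and turn $\xi_0$ in a plane complementary to~$H$. Since $\beta \ne 0$, the stabilizers span the whole
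three-dimensional algebra. This is a contradiction.

Conversely, the integral given at the end of Section~4 serves all orbits of one group at once.
Indeed, for $K \ne 0$ the vector $\be$ spans the line of vectors fixed by the group, and for $K=0$
the orbits are concentric circles or parallel lines.

Finally, different orbits are disjoint. So a simple closed curve made of arcs of orbits is a single closed
orbit, that is, a circle. This proves the last claim.

{\hfill $\Box$}

\bigskip

\begin{center}
\textbf{6. Rational integrals}
\end{center}
\medskip

For projective billiards, rational integrals give exotic integrable examples~\cite{G2}.
Nothing of the kind happens in a magnetic field, at least when the trajectories are circles.

\begin{theorem}\label{th3}
Let $\beta \ne 0$ and $K + \beta^2 > 0$. Suppose that a non-constant real rational function $F$ on $S$
satisfies~(\ref{even}) wherever both values are defined. Then the $C^2$ mirror $\gamma$ has constant curvature.
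\end{theorem}
{\tt Proof.} The ring $\cR$ of real polynomial functions on $S$ is factorial. For $K=0$ this is clear.
For $K \ne 0$ we recall the standard argument. Put $r = \sqrt{K+\beta^2}$ and $e = r - z$.
The element $e$ is prime, since $\cR/(e) = \re[x,y]/(x^2+y^2)$. With $X = x/e$ and $Y = y/e$ we have
$2r/e = 1 + K(X^2+Y^2)$. Hence $\cR[1/e]$ is a localization of $\re[X,Y]$, and $\cR$ is factorial by
Nagata's criterion. So we can write $F = P/R$, where $P$ and $R$ are coprime. They have only finitely many
common zeros on the complexification of~$S$.

Suppose that $\kappa$ is not constant. As in the proof of Lemma~\ref{l1}, choose an interval on which
$\kappa$ is non-constant, $\kappa \ne \beta$, and $\alpha_0$ avoids those zeros. Near $\alpha_0$ the function
$F$ is a smooth map to the projective line. It is constant on $\alpha_0$ by the argument of Proposition~\ref{p1}.
By Lemma~\ref{l1}, we may assume that $g$ is analytic.

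No complex point $\bb$ lies on all the complexified circles~$\omega_s$. Otherwise the vector
$g(s)^{-1}\bb = (x,y,z)$ would satisfy $x^2+y^2=1$ and $z = \beta$, and also $x' = \kappa y - z$ and
$y' = -\kappa x$ by~(\ref{xi}). Then $0 = xx'+yy' = -\beta x$. So $x \equiv 0$, $y \equiv \pm 1$,
and $\kappa \equiv \pm\beta$, contrary to our choice.

Thus, for all but isolated values of $s$, the restrictions of $P$ and $R$ to $\omega_s$ are coprime Laurent
polynomials $P_s, R_s$ in $\zeta = e^{i\varphi}$. By~(\ref{even}),
$P_s(\zeta)R_s(1/\zeta) = P_s(1/\zeta)R_s(\zeta)$. Hence $P_s(\zeta)$ and $P_s(1/\zeta)$ divide each other,
and $P_s(1/\zeta) = \chi\, \zeta^j P_s(\zeta)$ with $\chi \in \co$, $j \in {\mathbb Z}$.
Let $P_s \not\equiv 0$. It is real for $|\zeta|=1$, so its highest and lowest exponents are opposite, and $j=0$.
Applying the equality twice, we get $\chi^2 = 1$. Therefore $P^2$ satisfies~(\ref{even}) for these $s$,
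and by continuity for all~$s$. The same is true for~$R^2$. At least one of the two polynomials is
non-constant, which contradicts Theorem~\ref{th1}.

{\hfill $\Box$}

\bigskip

\begin{center}
\textbf{7. Polynomial integrals with arbitrary coefficients}
\end{center}
\medskip

It remains to justify the passage from Definition~\ref{d1} to condition~(\ref{even}).
For the tables considered in~\cite{BM1, BM3}, this was done there. We need a version that is local and holds
for all~$\beta \ne 0$. We obtain it by the dimension count familiar from the theory of Killing tensors.

\begin{prop}\label{p5}
If $\cF$ satisfies conditions 1) and 2) of Definition~\ref{d1}, then $\cF = F(\bc)$ for some real polynomial~$F$.
\end{prop}
{\tt Proof.} Take a conformal coordinate $w$ centred at a point of~$D$, and let $\theta$ be the angle
between the velocity and the real axis. Then $\cF = \sum_{|j| \le m} a_j(w)\, e^{ij\theta}$ for some~$m$.
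The flow is generated by the field
$$
Z \ = \ \nu\, \bigl(e^{i\theta}\partial_w + e^{-i\theta}\partial_{\bar w}\bigr) \, + \,
\bigl(\beta + b\, e^{i\theta} + \bar b\, e^{-i\theta}\bigr)\, \partial_{\theta}\, ,
$$
where $\nu > 0$ and $b$ are real-analytic functions of $w$ determined by the metric.
We have $Z\cF = 0$ in the sense of distributions. The coefficient of $e^{i(j+1)\theta}$ in this equation
expresses $\nu\, \partial_w a_j + ijb\, a_j$ through $a_{j+1}$, $a_{j+2}$, and $\partial_{\bar w}a_{j+2}$.
The operator $\partial_w$ is elliptic. So, by descending induction on $j$, all $a_j$ are real-analytic.

Let $W$ be the space of germs at $w=0$ of complex analytic solutions of $Z\cF = 0$ that have degree at most
$m$ in~$\theta$. Take a nonzero element of $W$, and let $\cF_d$ be the lowest homogeneous term of its Taylor
series in $w, \bar w$, of degree~$d$. This term is annihilated by
$e^{i\theta}\partial_w + e^{-i\theta}\partial_{\bar w}$. Hence
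$$
\cF_d \ = \ C(\theta)\, \bigl(w\, e^{-i\theta} - \bar w\, e^{i\theta}\bigr)^d .
$$
The coefficients of $w^d$ and $\bar w^d$ have degree at most $m$ in~$\theta$. It follows that $d \le m$ and
that $C$ is a trigonometric polynomial of degree at most $m-d$. Therefore
$$
\dim W \ \le \ \sum_{d=0}^{m} \bigl(2(m-d)+1\bigr) \ = \ (m+1)^2 .
$$

Polynomials of the centre already give that many solutions. For $K \ne 0$, take all polynomials of degree at most~$m$.
Their restrictions to the quadric $S$ form a space of dimension $\binom{m+3}{3} - \binom{m+1}{3} = (m+1)^2$.
For $K=0$, take the products $(x+iy)^j(x-iy)^l$ with $0 \le j, l \le m$. In both cases the functions $F(\bc)$ belong
to~$W$. Since $\bc$ is a submersion and $S$ is connected, they span a subspace of dimension $(m+1)^2$, which must be all of~$W$.

Thus $\cF = F(\bc)$ over a neighbourhood of each point of $D$, and we may replace $F$ by its real part.
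The polynomials obtained for two overlapping neighbourhoods agree on an open part of $S$, and hence on~$S$.
As $D$ is connected, one polynomial serves the whole of~$D$. By continuity the equality extends to the mirror.

{\hfill $\Box$}

\medskip

\end{document}
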